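\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}\newcommand{\dv}{\operatorname{div}}
\newcommand{\ls}{\lesssim}\newcommand{\Om}{\Omega}\newcommand{\eps}{\epsilon}
\newcommand{\bb}{\mathbf b}\newcommand{\bw}{\mathbf w}\newcommand{\ba}{\mathbf a}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}\newcommand{\cP}{\mathcal P}
\newcommand{\bH}{\mathbb H}\newcommand{\bD}{\mathbb D}\newcommand{\fp}{\mathfrak p}
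\newcommand{\lan}{\langle}\newcommand{\ran}{\rangle}

\begin{document}
\title{On the lower critical field in the BCS theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive Abrikosov's formula for the lower critical field from the three-dimensional BCS functional with a self-consistent magnetic field, at every positive temperature below the critical one. We also find the free energy of the mixed state, up to an error of the order of the energy of the vortex cores.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The BCS functional}
A type II superconductor keeps out a weak magnetic field and admits a stronger one in the form of quantized vortex lines. The threshold is the lower critical field $H_{c1}$, which Abrikosov \cite{Abr} computed from the Ginzburg--Landau (GL) theory. His formula is used throughout the superconducting phase \cite{dG}. However, the GL theory has been derived from the microscopic Bardeen--Cooper--Schrieffer (BCS) theory only near the critical temperature $T_c$ and for a prescribed field \cite{FHSS,DHM1,DHM2}. The case of a self-consistent field is pointed out as a problem in \cite{DHM1}. In this paper we obtain $H_{c1}$ and the energy of the vortex state directly from the BCS theory, for all $0<T<T_c$.

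We describe an infinite sample by periodic states of arbitrary period. Let $L\in\mathbb N$ and $\Om=[0,L)^3$. The vector potentials are of the form
\begin{equation}\label{A}
A=\tfrac12\bb\times x+A_{\rm per},\qquad \bb\in2\pi L^{-2}\Z^3,
\end{equation}
with $A_{\rm per}\in H^1_{\rm loc}$ real and $L\Z^3$-periodic. The field $B=\curl A$ has mean $\bb$, and we put $b=|\bb|$. Let $p=-i\nabla$ and $h_A=(p+A)^2-\mu$. This operator commutes with the magnetic translations $T_l\psi(x)=e^{\frac i2\bb\cdot(l\times x)}\psi(x+l)$, $l\in L\Z^3$.

A \emph{state} is an operator
\[
\Gamma=\begin{pmatrix}\gamma&\alpha\\ \bar\alpha&1-\bar\gamma\end{pmatrix},\qquad 0\le\Gamma\le1,
\]
on $L^2(\R^3)\oplus L^2(\R^3)$ which commutes with all $T_l\oplus\bar T_l$ and satisfies $\Tr_\Om(1+(p+A)^2)\gamma<\infty$. Here $\Tr_\Om X=\Tr 1_\Om X1_\Om$, and the bar denotes complex conjugation of the kernel. The free energy of the electrons in one cell is
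\[
\cF_{\rm el}(\Gamma,A)=\Tr_\Om h_A\gamma+T\Tr_\Om\Gamma\ln\Gamma+\int_{\Om\times\R^3}V(x-y)|\alpha(x,y)|^2\,dx\,dy .
\]
In an applied field $He_3$, $H\ge0$, the quantity to be minimized over $\Gamma$ and $A$ is the Gibbs free energy per unit volume,
\begin{equation}\label{GH}
\cG_H=|\Om|^{-1}\big(\cF_{\rm el}+\delta^{-2}\|B-He_3\|_{L^2}^2\big)=\cF+\delta^{-2}|\bb-He_3|^2,
\end{equation}
where $\cF:=|\Om|^{-1}(\cF_{\rm el}+\delta^{-2}\|B-\bb\|_{L^2}^2)$. Lebesgue norms and inner products of periodic functions are taken over $\Om$. The constant $\delta$ couples the electrons to the field. It is proportional to the ratio of the microscopic length to the penetration depth, so small $\delta$ is the type II regime.

\subsection{The superfluid density}
We make two assumptions.
\begin{enumerate}[label={[A\arabic*]}]
\item (Interaction) $V\in C_c^\infty(\R^3)$ is radial, nonzero and supported in the unit ball, with $V\le0$ and $\hat V\le0$. We write $V=-v^2$, $v\ge0$.
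\item (Temperature) $0<T<T_c$. That is \cite{HHSS}, the operator $h_0\coth(h_0/2T)+V$ has a negative eigenvalue.
\end{enumerate}
Under these assumptions the gap equation has a solution $\Delta_0$ with $\hat\Delta_0(p)=D(p^2-\mu)>0$; see Appendix \ref{app:gap}. With
\[
E(s)=\sqrt{s^2+D(s)^2},\qquad G(s)=\tanh(E(s)/2T)/E(s),
\]
the equation reads $\Delta_0=v^2G(h_0)\Delta_0$. The corresponding translation invariant state $\Gamma_0$ has the pair wave function $\alpha_0(x-y)$, where $\alpha_0=-\frac12G(h_0)\Delta_0$. Let $f_0=|\Om|^{-1}\cF_{\rm el}(\Gamma_0,0)$. The \emph{superfluid density} is given by Landau's formula,
\begin{equation}\label{ns}
n_s=\int_{\R^3}\Big[\frac{1-sG(s)}2-\frac{p^2}{6T\cosh^2(E(s)/2T)}\Big]_{s=p^2-\mu}\frac{dp}{(2\pi)^3}.
\end{equation}

\subsection{Results}
To locate the vortices, we measure the local distance to $(\Gamma_0,0)$ modulo gauge transformations. For $n\in\Z^3$, let $Q_n=n+(-10,10)^3$ and
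\begin{equation}\label{en}
e_n=\min_{\theta\in H^2(Q_n)}\Big\{\|A+\nabla\theta\|^2_{H^1(Q_n)}+\big\|v(x-y)\big(e^{-i\theta(x)-i\theta(y)}\alpha-\alpha_0\big)\big\|^2_{L^2(Q_n\times Q_n)}\Big\}.
\end{equation}
Fix a sufficiently small $\eps>0$. We call $n$ a \emph{core site} if $e_n>\eps^2$, and denote by $\mathfrak n$ the fraction of core sites in $\Om$.

The constants $c,C>0$, and those implied by $\ls$ and $O(\cdot)$, depend only on $V,\mu,T,\eps$. In particular, they are independent of $L$, $\bb$ and $\delta$. Let
\[
\ell=\min(\delta^{-1},b^{-1/2}).
\]

\begin{theorem}\label{thm:mixed}
Assume [A1] and [A2]. Then $n_s>0$, and there is $\delta_0>0$ such that the following holds for $\delta\le\delta_0$.
\begin{enumerate}
\item Every pair $(\Gamma,A)$ satisfies
\[
\cF\ge f_0+\frac{n_s}2\,b\ln\ell-C(b+b^2)+c\,\mathfrak n+\frac{c}{\delta^2|\Om|}\|B-\bb\|_{L^2}^2 .
\]
\item If $\bb=\pi j^2L^{-2}e_3$, with $j$ even and $b\le1$, then there is a pair with mean field $\bb$ and
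\[
\cF\le f_0+\frac{n_s}2\,b\ln\ell+Cb .
\]
\item If $0<b\le1$ and $\cF\le f_0+\frac{n_s}2b\ln\ell+Mb$, then $c_Mb\le\mathfrak n\le C_Mb$.
\end{enumerate}
\end{theorem}

Let $g(H)$ be the infimum of $\cG_H$ over all $L$, $\bb$, $A$ and $\Gamma$. The field-free state gives $g(H)\le f_0+\delta^{-2}H^2$. We define $H_{c1}$ as the supremum of the $H$ for which equality holds.

\begin{theorem}\label{thm:Hc1}
Assume [A1], [A2] and $\delta\le\delta_0$. Then
\begin{equation}\label{Hc1}
H_{c1}=\frac{n_s}4\,\delta^2\Big(\ln\frac1\delta+O(1)\Big).
\end{equation}
Moreover:
\begin{enumerate}
\item If $H<H_{c1}$, then $(\Gamma_0,0)$ is a minimizer, and every minimizer has $B=0$.
\item If $H_{c1}<H\le\frac12$, then along every minimizing sequence $\liminf b>0$ and, eventually, $cb\le\mathfrak n\le Cb$.
\item Let $\delta\to0$. If $H_{c1}\le H\ls H_{c1}$, then all limit points of $\bb$ along minimizing sequences equal $(H-H_{c1})e_3+o(H)$. If $H/H_{c1}\to\infty$ and $H\to0$, then $g(H)=f_0+(\frac{n_s}4+o(1))H\ln\frac1H$.
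\end{enumerate}
\end{theorem}

\subsection{Discussion}
1) In our units the flux quantum is $\Phi_0=\pi$ and the London depth is $\lambda_L=n_s^{-1/2}\delta^{-1}$. So \eqref{Hc1} is Abrikosov's formula
\[
H_{c1}=\frac{\Phi_0}{4\pi\lambda_L^2}\big(\ln\lambda_L+O(1)\big).
\]
The logarithm in Theorem \ref{thm:mixed} is cut off at the smaller of $\lambda_L$ and the distance between the vortices.

2) (Prescribed field) Take $\delta^2\le b/\pi$. The pair in Theorem \ref{thm:mixed}(2) then has $B\equiv\bb$. Hence the BCS free energy in a weak homogeneous field is $f_0+\frac{n_s}4b\ln\frac1b+O(b)$ at any fixed $T\in(0,T_c)$.

3) (Vortices) By Theorem \ref{thm:mixed}(3), the cores occupy a volume of order one per unit length of each flux quantum. The winding numbers are discussed at the end of Section \ref{sec:lower}.

4) (Assumptions) Examples for [A1] are $V=-\varphi*\varphi$, with $\varphi\ge0$ smooth, radial and of small support. For $\mu>0$ one has $T_c>0$ \cite{HHSS}. No weak coupling in $V$ and no symmetry of the states is assumed.

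5) (Limitations) We do not treat $T=0$, and our constants are not uniform as $T\to0$ or $T\to T_c$. We do not identify the $O(1)$ term in \eqref{Hc1} or the shape of the vortex lattice.

\medskip
\noindent\textbf{Literature.}
For the BCS functional see \cite{BLS,HHSS,HS}, and for the translation invariance of its minimizers without a field, \cite{DGHL}. The GL functional was derived from it in \cite{FHSS}, and for fields with nonzero flux in \cite{DHM1,DHM2}. In these works the field is given and $|T-T_c|\ls|B|$. Critical points near $T_c$, without a magnetic field, are treated in \cite{FHO}. The shift of $T_c$ in a homogeneous field, which is related to the \emph{upper} critical field, is computed in \cite{FHL,DHM1}. Chenn and Sigal \cite{CS2} proved the existence of vortex lattice solutions of the Bogoliubov--de Gennes equations in two dimensions. The thermodynamics of flux expulsion in a BCS-like model is studied in \cite{BP}.

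Within the GL theory, the lower critical field and the mixed state are well understood; see \cite{SS} in two dimensions and \cite{BJOS,Rom} in three. These results do not apply at a fixed $T<T_c$, where the BCS functional does not reduce to the GL functional in the cores. We know of no earlier derivation of $H_{c1}$ from the BCS theory.

\medskip
\noindent\textbf{Approach.}
We adapt the idea by which Chenn and Sigal \cite{CS1} derived the Poisson--Boltzmann equation from the reduced Hartree--Fock equation. One linearizes around the reference state and separates low and high momenta. High momenta are controlled roughly, by positivity. At low momenta the linearized map is expanded, and its value at zero momentum is the macroscopic coefficient. In \cite{CS1} this coefficient is the Debye screening mass. Here it is $n_s$.

A vortex is not a small perturbation, so the Lyapunov--Schmidt reduction of \cite{CS1} has to be replaced by an inequality. We subtract a small, slowly varying field $\cA$ from the vector potential. The resulting change of energy is computed from the low-momentum expansion. What remains, including the cores, is controlled by a nonlinear positivity estimate, whose constant need not be sharp. The subtraction resembles the energy splitting of \cite{LM}, and the positivity estimate is modelled on the a priori bounds of \cite{FHSS} and the Birman--Schwinger argument of \cite{FHL}.

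We build $\cA$ as a superposition of circular currents. This combines the Fefferman--de la Llave decomposition of the Coulomb energy \cite{FdL} with the integrality of winding numbers, and it takes the place of the ball construction of \cite{Jer,San}.

Section \ref{sec:prelim} contains preliminaries. Section \ref{sec:main} proves both theorems from three propositions, which are established in Sections \ref{sec:lin}--\ref{sec:pos}.

\section{Pair field and vortex cores}\label{sec:prelim}

\subsection{Elimination of the state}
Let $\eta_0=-v\alpha_0$. A \emph{configuration} is a pair $u=(A,\zeta)$, where $A\in H^1_{\rm loc}$ is real and $\eta:=\eta_0(x-y)+\zeta(x,y)$ is a symmetric $L^2_{\rm loc}$ kernel supported in $|x-y|\le1$. Gauge transformations act by
\[
u\mapsto u^\theta:\qquad A\mapsto A+\nabla\theta,\quad \eta\mapsto e^{-i\theta(x)-i\theta(y)}\eta .
\]
We call $u$ \emph{magnetically periodic} if $A$ has the form \eqref{A} and $\eta$ transforms under the $T_l$ as $\alpha$ does. If in addition $\bb=0$, we call $u$ \emph{periodic}. A vector field $\cA$ is identified with $(\cA,0)$. Functions multiply $\zeta$ through the midpoint $X=(x+y)/2$.

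Let $\Delta$ be the operator with the kernel $2v(x-y)\eta(x,y)$. For $\omega\in\pi T(2\Z+1)$, put
\[
\bH^t=\begin{pmatrix}h_A&t\Delta\\ t\bar\Delta&-\bar h_A\end{pmatrix},\qquad \bD=\bH^1-\bH^0,\qquad R^t_\omega=(\bH^t-i\omega)^{-1}.
\]
For magnetically periodic $u$, with $\|\eta\|$ the norm of $L^2(\Om\times\R^3)$, we define
\begin{align}
\cN(A)&=-T\Tr_\Om\ln(1+e^{-h_A/T}),\notag\\
\cP(u)&=\|\eta\|^2+\frac T2\sum_\omega\int_0^1\Tr_\Om(\bD R^t_\omega\bD R^0_\omega)\,t\,dt.\label{P}
\end{align}

\begin{lemma}\label{lem:gibbs}
We have
\begin{equation}\label{gibbs}
\min_\Gamma\big\{\cF_{\rm el}(\Gamma,A)+\|\eta+v\alpha\|^2\big\}=\cN(A)+\cP(u),
\end{equation}
and the minimum is attained at $\Gamma_u=(1+e^{\bH^1/T})^{-1}$.
\end{lemma}
\begin{proof}
The expression in braces equals $\Tr_\Om(h_A\gamma+T\Gamma\ln\Gamma)+\operatorname{Re}\Tr_\Om\Delta\bar\alpha+\|\eta\|^2$. First replace $\Delta$ by $\Delta_N=P_N\Delta\bar P_N$, where $P_N=1(h_A\le N)$. Each magnetic Bloch fibre of $\bH^1$ is then the direct sum of a finite matrix and a block diagonal operator. By the Gibbs variational principle \cite{BLS,FHSS}, the minimum is attained at $(1+e^{\bH^1/T})^{-1}$ and equals
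\begin{equation}\label{Phi}
\cN(A)+\|\eta\|^2-\tfrac12\Tr_\Om\big[\Phi((\bH^1)^2)-\Phi((\bH^0)^2)\big],
\end{equation}
where
\[
\Phi(s)=T\ln\Big(2\cosh\frac{\sqrt s}{2T}\Big)=T\ln2+T\sum_{\omega>0}\ln(1+s/\omega^2).
\]
Differentiate $\Tr_\Om\Phi((\bH^t)^2)$ in $t$, and use $\tanh(x/2T)=2T\sum_\omega(x-i\omega)^{-1}$ and $\Tr_\Om\bD R^0_\omega=0$. This turns \eqref{Phi} into $\cN+\cP$.

As $N\to\infty$, $\Delta_N\to\Delta$ in the Hilbert--Schmidt norm per cell, and $\|\Delta_N\|\le\|\Delta\|$. So \eqref{P} converges, and so does the functional at fixed $\Gamma$. The minimizers have bounded kinetic energy and converge strongly to $\Gamma_u$. By lower semicontinuity, $\Gamma_u$ is a minimizer.
\end{proof}

The gap equation says that $\eta+v\alpha=0$ for $u=0$ and $\Gamma=\Gamma_0$. Hence $\cN(0)+\cP(0)=|\Om|f_0$.

Let $\cC$ be the set of configurations with $\|\eta\|_{L^2(Q_n\times Q_n)}\le K$ for all $n$. The constant $K$ is fixed so large that $\cC$ contains a neighbourhood of $u=0$ and the next lemma holds.

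\begin{lemma}\label{lem:descent}
For every pair $(\Gamma,A)$ there is a magnetically periodic $u=(A,\zeta)\in\cC$ such that $\cF_{\rm el}(\Gamma,A)\ge\cN(A)+\cP(u)+\|\eta+v\alpha\|^2$.
\end{lemma}
\begin{proof}
Let $\Gamma_1$ be the minimizer in \eqref{gibbs} for the kernel $-v\alpha$, and put $\eta=-v\alpha_1$. Using \eqref{gibbs} twice,
\[
\cF_{\rm el}(\Gamma,A)\ge\cF_{\rm el}(\Gamma_1,A)+\|\eta+v\alpha\|^2\ge\cN(A)+\cP(u)+\|\eta+v\alpha\|^2 .
\]
The operator $\Delta$ which defines $\Gamma_1$ has the kernel $2V(x-y)\alpha(x,y)$. Writing $V$ as a Fourier integral gives $\|\Delta\|\ls\|\hat V\|_{L^1}$. Now $\alpha_1$ is the off-diagonal entry of $T\sum_\omega R^0_\omega\bD R^1_\omega$. By the diamagnetic inequality, the kernel of $((p+A)^2+|\omega|)^{-1}$ is dominated by that of $(p^2+|\omega|)^{-1}$. So the Hilbert--Schmidt norm satisfies $\|1_{Q_n}R^0_\omega\|_{S^2}\ls|\omega|^{-1/4}$. Thus $\|1_{Q_n}\alpha_1\|_{S^2}\ls\sum_\omega|\omega|^{-5/4}\ls1$.
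\end{proof}

\subsection{Local norms}
For a cube $Q$, let $\|u\|_Q^2=\|A\|^2_{H^1(Q)}+\|\zeta\|^2_{L^2(Q\times Q)}$. We put
\[
|u|_n=\|u\|_{n+(-2,2)^3},\qquad \|u\|_\infty=\sup_n|u|_n,\qquad \|u\|^2=\sum_{n\in\Om}|u|_n^2,
\]
the last for periodic $u$. In agreement with \eqref{en}, we define
\[
e_n(u)=\min_\theta\|u^\theta\|^2_{Q_n},\qquad \cE(u)=\sum_{n\in\Om}e_n(u),\qquad \Sigma(u)=\{n:e_n(u)>\eps^2\}.
\]
For a periodic set $\Sigma\subset\Z^3$, $|\Sigma|$ is the number of its points in $\Om$.

\begin{lemma}\label{lem:gauge}
Let $Q$ be a cube of side between $4$ and $20$. If $\|u\|_Q\le s$ and $\|u^\theta\|_Q\le s$, then $\|\theta-\pi j\|_{H^2(Q)}\ls s$ for some $j\in\Z$.
\end{lemma}
\begin{proof}
Since $\|\nabla\theta\|_{H^1(Q)}\le2s$, we have $\theta=\tau+O(s)$ in $H^2(Q)\subset L^\infty(Q)$, with a constant $\tau$. Also $\|(e^{-i\theta(x)-i\theta(y)}-1)\eta_0\|_{L^2(Q\times Q)}\le2s$. Hence $|e^{2i\tau}-1|\ls s$.
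\end{proof}

\subsection{Removal of the cores}
Adding $\pi$ to $\theta$ does not change $u^\theta$. We say that $w=u^\theta$ \emph{off} $\Sigma$ if the following holds: $\theta$ is defined modulo $\pi$ on the set $\{\dist(x,\Sigma)>20\}$, is locally in $H^2$, and $w=u^\theta$ in every ball contained in this set.

\begin{lemma}\label{lem:remove}
For every magnetically periodic $u$ there is a periodic $w$ such that $w=u^\theta$ off $\Sigma(u)$, $\|w\|_\infty\ls\eps$ and $\|w\|^2\ls\cE(u)$. The constants in these two bounds do not depend on $\eps$.
\end{lemma}
\begin{proof}
Let $\chi_n=\chi(\cdot-n)$ be a smooth partition of unity, with $\chi$ supported in $(-1,1)^3$. For $n\notin\Sigma(u)$ choose a minimizer $\theta_n$ for $e_n(u)$, compatibly with the magnetic translations. Put $\Psi=\sum_{n\notin\Sigma(u)}\chi_ne^{2i\theta_n}$.

Call $n$ \emph{regular} if no $n'$ with $|n'-n|_\infty\le5$ lies in $\Sigma(u)$. For regular $n$, let $s_n^2=\sum_{|n'-n|_\infty\le5}e_{n'}\ls\eps^2$. By Lemma \ref{lem:gauge}, $\Psi e^{-2i\theta_n}=1+O(s_n)$ in $H^2(n+(-5,5)^3)$. On this cube, therefore, $\Psi=|\Psi|e^{2i\theta}$ with $\theta-\theta_n=O(s_n)$ in $H^2$, and $u^\theta$ has norm $O(s_n)$. The function $\theta$ is determined by $\Psi$ modulo $\pi$. So $w=\sum_{n\ \rm regular}\chi_nu^\theta$ is well defined and has the stated properties.
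\end{proof}

We write $\bw$ for the vector part of $w$. It is the superfluid velocity, cut off near the cores.

\section{Mixed state: Proof of Theorems \ref{thm:mixed} and \ref{thm:Hc1}}\label{sec:main}

\subsection{Linearized map}
The proof rests on the following three propositions.

\begin{proposition}\label{prop:pos}
For every magnetically periodic $u\in\cC$,
\[
|\cN(A)-\cN(0)|\ls\|B\|^2_{L^2},\qquad \cP(u)-\cP(0)\ge c\,\cE(u)-C\|B\|^2_{L^2}.
\]
\end{proposition}

No smallness of $u$ or $B$ is required here. We show in Section \ref{sec:nonlin} that $\cP$ is smooth near $0$ on periodic configurations. The proposition then gives $\cP'(0)=0$. The linearized map is the bilinear form $\cM=\frac12\cP''(0)$.

\begin{proposition}\label{prop:lin}
We have $n_s>0$. For a real periodic vector field $\cA$ and a periodic $w$,
\begin{align*}
|\cM(\cA,w)-n_s\lan\cA,\bw\ran|&\ls\|\nabla\cA\|_{L^2}\|w\|,\\
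|\cM(\cA,\cA)-n_s\|\cA\|^2_{L^2}|&\ls\|\nabla\cA\|^2_{L^2}.
\end{align*}
\end{proposition}

\begin{proposition}\label{prop:nonlin}
There is $\eps_0>0$ with the following property. Let $\cA$ and $w$ be as above, with $\|\cA\|_\infty,\|w\|_\infty\le\eps_0$. Then
\begin{equation}\label{taylor}
|\cP(w+\cA)-\cP(w)-\cM(\cA,\cA)-2\cM(\cA,w)|\ls\sum_{n\in\Om}|\cA|_n^3+\|\cA\|_\infty\|w\|^2 .
\end{equation}
If, in addition, $u\in\cC$ is magnetically periodic and $w=u^\theta$ off a periodic set $\Sigma$, then
\begin{align}
|\cP(u)-\cP(w)|&\ls|\Sigma|,\label{comp1}\\
|\cP(u+\cA)-\cP(u)-\cP(w+\cA)+\cP(w)|&\ls\|\cA\|_\infty|\Sigma|.\label{comp2}
\end{align}
\end{proposition}

None of these statements involves $\eps$. We take $\eps$ so small that Lemma \ref{lem:remove} gives $\|w\|_\infty\le\eps_0$.

\subsection{Splitting off the low momenta}
Let $u\in\cC$ be magnetically periodic, let $\Sigma=\Sigma(u)$, and let $w$ be given by Lemma \ref{lem:remove}. Let $\varphi$ be a smooth radial probability density supported in the unit ball, and $\varphi_\rho=\rho^{-3}\varphi(\cdot/\rho)$.

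\begin{proposition}\label{prop:split}
There are $\rho\ge1$ and $\eps_2>0$, independent of $u$ and $L$, such that
\[
\cP(u)-\cP(0)+C\|B\|^2_{L^2}\ge c|\Sigma|+2n_s\lan\ba,\varphi_\rho*\bw\ran-n_s\|\ba\|^2_{L^2}-C\|\ba\|^3_{L^3}
\]
for every real, periodic, divergence-free $\ba$ with $\|\ba\|_{L^\infty}\le\eps_2$.
\end{proposition}
\begin{proof}
Let $\cA$ be real, periodic and divergence-free, with $\|\cA\|_\infty\le\eps_1$, where $\eps_1\ll\eps$ is chosen below. Put $u'=u-\cA$, $\Sigma'=\Sigma(u')$ and $\cE'=\cE(u')$. Let $w'=(u')^{\theta'}$ off $\Sigma'$ be given by Lemma \ref{lem:remove}. Since $e_n(u)^{1/2}\le e_n(u')^{1/2}+C\eps_1$, we have $e_n(u')\ge\eps^2/4$ on $\Sigma$. Therefore
\begin{equation}\label{count}
|\Sigma|+|\Sigma'|+\|w'\|^2\ls\cE'.
\end{equation}
Proposition \ref{prop:pos} gives
\begin{equation}\label{high}
\cP(u')-\cP(0)\ge c_0\cE'-C\|B\|^2_{L^2}-C\|\nabla\cA\|^2_{L^2}.
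\end{equation}
By \eqref{comp2}, \eqref{taylor}, Proposition \ref{prop:lin}, \eqref{count} and Young's inequality,
\begin{equation}\label{low}
\cP(u)-\cP(u')\ge n_s\|\cA\|^2_{L^2}+2n_s\lan\cA,\bw'\ran-C\|\nabla\cA\|_{L^2}^2-C\sum_{n\in\Om}|\cA|_n^3-\big(\tfrac{c_0}4+C\eps_1\big)\cE'.
\end{equation}

Next we replace $\bw'$ by $\bw$. Away from $\Sigma\cup\Sigma'$, both $u^\theta=w$ and $u^{\theta'}=w'+\cA$ are locally $O(\eps)$. By Lemma \ref{lem:gauge}, $\theta'-\theta$ has there a unique small branch $\vartheta$. It is single-valued, periodic, and $O(\eps)$ in $H^2$ on unit cubes. Also $\bw'+\cA-\bw=\nabla\vartheta$ there.

Let $\chi$ be a periodic cutoff with bounded gradient, which vanishes within distance $30$ of $\Sigma\cup\Sigma'$ and equals $1$ beyond distance $31$. The field $\bw'+\cA-\bw-\nabla(\chi\vartheta)$ is supported within distance $31$ of $\Sigma\cup\Sigma'$ and is bounded in $L^2$ on unit cubes. As $\dv\cA=0$, we obtain from \eqref{count}
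\[
\lan\cA,\bw'\ran=\lan\cA,\bw\ran-\|\cA\|^2_{L^2}+O(\eps_1\cE').
\]
Insert this in \eqref{low}, add \eqref{high}, and fix $\eps_1$ small. This gives
\[
\cP(u)-\cP(0)+C\|B\|^2_{L^2}\ge c|\Sigma|+2n_s\lan\cA,\bw\ran-n_s\|\cA\|^2_{L^2}-C_1\|\nabla\cA\|^2_{L^2}-C\sum_{n\in\Om}|\cA|_n^3 .
\]

Finally take $\cA=\varphi_\rho*\ba$. There is $c_1>0$ with $|\hat\varphi(q)|^2\le(1+c_1q^2)^{-1}$ for all $q$. If $c_1\rho^2\ge C_1/n_s$, then
\[
n_s\|\cA\|^2_{L^2}+C_1\|\nabla\cA\|^2_{L^2}\le n_s\|\ba\|^2_{L^2}.
\]
Moreover $\sum_n|\cA|_n^3\ls\|\ba\|_{L^3}^3$ and $\|\cA\|_\infty\ls\|\ba\|_{L^\infty}$. The claim follows.
\end{proof}

\subsection{Lower bound: Proof of Theorem \ref{thm:mixed}(1) and (3)}\label{sec:lower}
Let $u$, $w$ and $\Sigma$ be as above. Let $\mathcal D_r(x)$ be the disc of radius $r$ centred at $x$ and perpendicular to $\bb$, oriented by $\bb$. (If $b=0$, take any direction.) For a periodic vector field $\mathbf f$, let $(I_r\mathbf f)(x)$ be its circulation along $\partial\mathcal D_r(x)$.

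The operator $I_r$ is a Fourier multiplier of modulus $2\pi r|J_1(r|q_\perp|)|$. Here $J_1$ is the Bessel function and $q_\perp$ is the component of $q$ in the plane of the disc. Since $\int_0^\infty J_1(t)^2dt/t=\frac12$,
\begin{equation}\label{bessel}
\int_0^\infty\|I_r\mathbf f\|^2_{L^2}\,d\nu(r)\le\|\mathbf f\|^2_{L^2},\qquad d\nu(r):=\frac{dr}{2\pi^2r^3}.
\end{equation}

Let $X_r=I_r(\varphi_\rho*\bw)$, let $F_r(x)$ be the flux of $\varphi_\rho*B$ through $\mathcal D_r(x)$, and put $Y_r=F_r-X_r$. Since $\bw$ is periodic, $X_r$ has mean zero. So
\begin{equation}\label{meanY}
\int_\Om Y_r=\pi r^2b|\Om|,\qquad \|F_r\|_{L^2}\le\pi r^2\|B\|_{L^2}.
\end{equation}
Suppose $\partial\mathcal D_r(x)$ is at distance more than $\rho+20$ from $\Sigma$. Then $\bw-A=\nabla\theta$ near all its translates by at most $\rho$. The increment of $\theta$ along these translates is one and the same multiple of $\pi$. Hence $Y_r(x)\in\pi\Z$. For $r\ge1$, the remaining centres $x\in\Om$ form a set of measure $O(r|\Sigma|)$.

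Let $R$ be a large constant and $\ell'=\ell/\sqrt{2n_s}$. Assume first that $\ell'>R$, and define
\[
\lambda_r=-\pi\,1(Y_r\ge\pi),\qquad \ba=\int_R^{\ell'}I_r^*\lambda_r\,d\nu(r).
\]
The field $\ba$ is divergence-free, because $I_r$ annihilates gradients. The norm of $I_r^*$ on every $L^p$ is at most $2\pi r$, so $\|\ba\|_{L^\infty}\le1/R\le\eps_2$. The dual of \eqref{bessel} gives $\|\ba\|^2_{L^2}\le\int\|\lambda_r\|^2_{L^2}d\nu$. By H\"older's inequality,
\[
\|\ba\|^3_{L^3}\ls\Big(\int_R^{\ell'}r^{-2}\|\lambda_r\|_{L^2}^{2/3}dr\Big)^3\ls\int_R^{\ell'}r^{-1/2}\|\lambda_r\|^2_{L^2}\,d\nu .
\]
With $\kappa_r=Cr^{-1/2}$, Proposition \ref{prop:split} now yields
\begin{equation}\label{circles}
\cP(u)-\cP(0)+C\|B\|^2_{L^2}\ge c|\Sigma|+n_s\int_R^{\ell'}\!\!\int_\Om\big[2\lambda_rX_r-(1+\kappa_r)\lambda_r^2\big]dx\,d\nu .
\end{equation}

Put $\tau_r=r/2\ell'$, and take $R$ so large that $\kappa_r+\tau_r\le\frac34$. We claim that, pointwise,
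\begin{equation}\label{pointwise}
2\lambda_rX_r-(1+\kappa_r)\lambda_r^2\ge(1-\kappa_r-\tau_r)\pi Y_r-\tau_r^{-1}F_r^2-\pi^2\,1(0<Y_r<\pi).
\end{equation}
If $Y_r<\pi$, the left side is zero and the right side is nonpositive. If $Y_r\ge\pi$, the left side equals $2\pi Y_r-2\pi F_r-(1+\kappa_r)\pi^2$. In this case use $2\pi F_r\le\tau_r\pi^2+\tau_r^{-1}F_r^2$ and $\pi^2\le\pi Y_r$.

The last term of \eqref{pointwise} is nonzero only on a set of measure $O(r|\Sigma|)$. By \eqref{meanY}, the double integral in \eqref{circles} is therefore at least
\[
\tfrac12b|\Om|\big(\ln(\ell'/R)-C\big)-\ell'^2\|B\|^2_{L^2}-CR^{-1}|\Sigma|,
\]
where $C$ does not depend on $R$. We fix $R$ so large that the last term is absorbed by $c|\Sigma|$. Using also the bound on $\cN$ in Proposition \ref{prop:pos}, we get
\begin{equation}\label{lowerP}
\cN(A)+\cP(u)-|\Om|f_0\ge\frac{n_s}2b|\Om|(\ln\ell-C)+c|\Sigma|-\Big(C+\frac{\ell^2}2\Big)\|B\|^2_{L^2}.
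\end{equation}
If $\ell'\le R$, then \eqref{lowerP} follows from Proposition \ref{prop:split} with $\ba=0$.

Now let $(\Gamma,A)$ be any pair. Take $u$ from Lemma \ref{lem:descent}, and apply \eqref{lowerP} with the threshold $\eps/2$ in place of $\eps$. By the triangle inequality, $\mathfrak n|\Om|\ls|\Sigma|+\|\eta+v\alpha\|^2$. Furthermore, $\|B\|^2_{L^2}=\|B-\bb\|^2_{L^2}+b^2|\Om|$. We have $\ell^2b^2\le b$ and, for small $\delta$, $C+\ell^2/2\le\frac34\delta^{-2}$. This proves (1).

Under the hypothesis of (3), part (1) gives $\mathfrak n\le C_Mb$ and $\|B\|^2_{L^2}\le C_Mb|\Om|$. Apply Lemma \ref{lem:remove} to the configuration with $\eta=-v\alpha$. The field $B-\curl\bw$ has mean $\bb$ and vanishes beyond distance $20$ from the core sites. Hence $b\le C\mathfrak n+C_M(\mathfrak nb)^{1/2}$, which gives $\mathfrak n\ge c_Mb$. \qed

\medskip
\noindent\textbf{Remark.} Inequality \eqref{pointwise} remains true if $\frac\pi4\dist(Y_r,[0,\pi])$ is added on the right. Let $\Gamma$ satisfy the hypothesis of (3) and the Bogoliubov--de Gennes equation, $\Gamma=\Gamma_u$ with $\eta=-v\alpha$. Then $\iint\dist(Y_r,[0,\pi])\,dx\,d\nu\le C_Mb|\Om|$, while $\iint Y_r\,dx\,d\nu$ is of order $b|\Om|\ln\ell$. So winding numbers $Y_r/\pi$ other than $0$ and $1$ carry only a fraction $O(1/\ln\ell)$ of the total. In this averaged sense the vortices are singly quantized and of one sign.

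\subsection{Upper bound: Proof of Theorem \ref{thm:mixed}(2)}
For $b=0$ take $(\Gamma_0,0)$. Otherwise let $a=L/j=\sqrt{\pi/b}$ and $\ell_1=\min(a,\delta^{-1})$, so that $\ell\le\ell_1\le\sqrt\pi\,\ell$. We put vortex lines at $a\Z^2\times\R$. Their total length in $\Om$ is $b|\Om|/\pi$.

Choose $\beta\in C_c^\infty(\R^2)$ with $\sum_{n\in\Z^2}\beta(\cdot-n)=1$, so that $\int\beta=1$. There is a compactly supported planar field $\mathbf f_1$ such that $\mathbf f_1+x^\perp/2|x|^2$ is smooth and $\curl\mathbf f_1=\pi\beta$ away from $0$. Indeed, cut off $-x^\perp/2|x|^2$ and correct its curl, which is off by a smooth compactly supported function of mean zero. With $x'=(x_1,x_2)$, define
\[
\mathbf f(x)=\sum_{z\in a\Z^2}\frac1{\ell_1}\mathbf f_1\Big(\frac{x'-z}{\ell_1}\Big),\qquad B(x)=\sum_{z\in a\Z^2}\frac\pi{\ell_1^2}\beta\Big(\frac{x'-z}{\ell_1}\Big)e_3 .
\]
The mean of $B$ is $\bb$, and $\|B\|^2_{L^2}\ls\ell_1^{-2}b|\Om|$. If $\ell_1=a$, then $B\equiv\bb$. So in both cases
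\begin{equation}\label{field}
\|B\|^2_{L^2}+\delta^{-2}\|B-\bb\|^2_{L^2}\ls b|\Om|.
\end{equation}

Take $A$ of the form \eqref{A} with $\curl A=B$. Off the lines, $\mathbf f-A=\nabla\theta$ with $\theta$ defined modulo $\pi$. Let $\chi$ be a smooth periodic cutoff which vanishes within distance $R_1$ of the lines and equals $1$ beyond distance $2R_1$. Let $u$ be the configuration with this $A$ and
\[
\eta(x,y)=\chi(X)\,e^{i\theta(x)+i\theta(y)}\eta_0(x-y),
\]
where the branch of $\theta$ is continuous along $[x,y]$. Modulo $\pi$, the function $\theta(x+l)-\theta(x)+\frac12\bb\cdot(l\times x)$ is constant. Adding a constant vector to $A$, we make it zero for $l=Le_1,Le_2,Le_3$. Then $u\in\cC$ is magnetically periodic.

Let $d$ be the distance to the nearest line. The field $\mathbf f$ is supported in $d\ls\ell_1$. There $|\mathbf f|\le1/2d+C/\ell_1$, $|\mathbf f|\ls d^{-1}$ and $|\nabla\mathbf f|\ls d^{-2}$. So $\cA=\chi\mathbf f$ satisfies $\|\cA\|_\infty\le\eps_0$ for a fixed large $R_1$, and
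\[
\|\cA\|^2_{L^2}\le\Big(\frac\pi2\ln\ell+C\Big)\frac{b|\Om|}\pi,\qquad \|\nabla\cA\|^2_{L^2}+\sum_{n\in\Om}|\cA|_n^3\ls b|\Om| .
\]
Let $\Sigma$ be the set of sites within distance $2R_1$ of the lines. Then $|\Sigma|\ls b|\Om|$ and $(\cA,0)=u^\theta$ off $\Sigma$. By \eqref{comp1}, \eqref{taylor} with $w=0$, and Proposition \ref{prop:lin},
\[
\cP(u)-\cP(0)\le\Big(\frac{n_s}2\ln\ell+C\Big)b|\Om|.
\]
Since $\cF_{\rm el}(\Gamma_u,A)\le\cN(A)+\cP(u)$, Proposition \ref{prop:pos} and \eqref{field} complete the proof. \qed

\subsection{Proof of Theorem \ref{thm:Hc1}}
The numbers $\pi j^2/L^2$ are dense in $\R_+$. So Theorem \ref{thm:mixed}(2) gives
\begin{equation}\label{gup}
g(H)\le f_0+\frac{n_s}2b\ln\ell+Cb+\delta^{-2}(b-H)^2\qquad\text{for all }0\le b\le1 .
\end{equation}
With $b=\delta^2$, this is less than $f_0+\delta^{-2}H^2$ once $H>\frac{n_s}4\delta^2(\ln\frac1\delta+C)$.

Conversely, $\ln\ell=\ln\frac1\delta-\frac12\ln_+(b/\delta^2)$, and the last term is dominated by $\delta^{-2}b$ up to an additive constant. Theorem \ref{thm:mixed}(1) and \eqref{GH} thus give, for every pair,
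\begin{equation}\label{glow}
\cG_H-f_0-\delta^{-2}H^2\ge b\Big(\frac{n_s}2\ln\frac1\delta-C-\frac{2H}{\delta^2}\Big)+\frac c{\delta^2|\Om|}\|B-\bb\|^2_{L^2}.
\end{equation}
These two bounds prove \eqref{Hc1}.

(1) The left side of \eqref{glow} is affine in $H$. It is nonnegative at $H=0$, hence on all of $[0,H_{c1}]$. If it vanishes at some $H<H_{c1}$, it must vanish at $H=0$. Then \eqref{glow} gives $b=0$ and $B=0$.

(2) We have $\cG_H\ge f_0+\delta^{-2}(H^2-2Hb)$ and $g(H)<f_0+\delta^{-2}H^2$. So $\liminf b>0$. If $b\ge1$, then $\cG_H\ge f_0+c\delta^{-2}$ by Theorem \ref{thm:mixed}(1), whereas $g(H)\le f_0+C$ by \eqref{gup}. So eventually $b\le1$. By \eqref{GH} and \eqref{gup},
\[
\cF\le f_0+\frac{n_s}2b\ln\ell+Cb+(\cG_H-g(H)),
\]
and Theorem \ref{thm:mixed}(3) applies.

(3) Let $t=\delta^2\ln\frac1\delta$, $\bb=t\xi$ and $H=t\sigma$, with $\sigma$ bounded. Since $\ln_+(b/\delta^2)\le|\xi|+\ln\ln\frac1\delta$,
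\[
\frac{\cG_H-f_0}{t\ln(1/\delta)}\ge\frac{n_s}2|\xi|+|\xi-\sigma e_3|^2-o(1)(|\xi|+|\xi|^2).
\]
The first two terms form a uniformly convex function of $\xi$, minimal at $(\sigma-n_s/4)_+e_3$. By \eqref{gup}, the minimum is reached up to $o(1)$. This proves the first claim.

In the second regime, \eqref{gup} with $b=H$ gives the upper bound. Along minimizing sequences, Theorem \ref{thm:mixed}(1) then gives $\delta^{-2}(b-H)^2\ls b+H\ln\frac1H$. Hence $b=H(1+o(1))$, and the same inequality of Theorem \ref{thm:mixed}(1) yields the lower bound. \qed

\section{Analysis of the linearized map. Proof of Proposition \ref{prop:lin}}\label{sec:lin}

We use the local densities $\fp_m$, defined in \eqref{pm} below, and their derivative bounds \eqref{deriv}. The proof of these bounds does not use the present section.

Let $\xi=(k,\zeta)$ and $\xi'=(k',\zeta')$ be independent of $X$, so that $\zeta$ and $\zeta'$ are even functions of $x-y$. Define
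\[
M_q(\xi,\xi')=\tfrac12\fp_0''(0)(e^{iq\cdot X}\xi,e^{-iq\cdot X}\xi'),\qquad q\in\R^3 .
\]
By \eqref{deriv}, $M_q$ has two bounded derivatives for $|q|\le1$. For $|q|\ge1$,
\[
|M_q(\xi,\xi')|\ls(|q||k|+\|\zeta\|)(|q||k'|+\|\zeta'\|).
\]
The functional $\cP$ is invariant under all translations of periodic configurations. So, in terms of Fourier coefficients in $X$,
\begin{equation}\label{fibres}
\cM(w,w')=|\Om|\sum_{q\in2\pi L^{-1}\Z^3}M_q(\hat w(q),\hat w'(-q)).
\end{equation}
It is also invariant under the inversion $(A,\eta)\mapsto(-A(-x),\eta(-x,-y))$. Hence
\[
M_{-q}\big((k,\zeta),(k',\zeta')\big)=M_q\big((-k,\zeta),(-k',\zeta')\big).
\]
This holds for $q\in2\pi L^{-1}\Z^3$ and every $L$, and so for all $q$ by continuity. Thus the $kk'$ block of $M_q$ is even in $q$, and the $k\zeta'$ block vanishes at $q=0$. In particular, eliminating the pair field at zero momentum does not change the $kk'$ block.

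To compute this block, take $u=(k,0)$ with a constant real $k$. Let $s=p^2-\mu$ and $E_k=((s+k^2)^2+D(s)^2)^{1/2}$. At momentum $p$, the eigenvalues of $\bH^1$ are $2k\cdot p\pm E_k$. Since $\cN(k)=\cN(0)$, formula \eqref{Phi} gives
\[
\frac{\cN(0)+\cP(u)}{|\Om|}=\int\eta_0^2+\frac12\int\Big[s+k^2-\sum_\pm\Phi\big((E_k\pm2k\cdot p)^2\big)\Big]\frac{dp}{(2\pi)^3}.
\]
The derivative of $\Phi(E^2)$ in $E$ is $\frac12\tanh(E/2T)$. Expanding in $k$ and averaging over the directions of $p$, we find that the quadratic term is $n_sk^2$, with $n_s$ given by \eqref{ns}. Therefore, for all $q$,
\[
|M_q((k,0),(k',0))-n_sk\cdot k'|\ls q^2|k||k'|,\qquad |M_q((k,0),(0,\zeta'))|\ls|q||k|\|\zeta'\| .
\]
By \eqref{fibres}, these imply the two estimates of the proposition.

It remains to show that $n_s>0$. Suppose $\|u^\theta\|_{Q_0}\le r$ for $u=(k,0)$ with $k$ small. Then $\theta=-k\cdot x+\tau+O(r)$ uniformly on $Q_0$. So $e^{2i(k\cdot X-\tau)}-1=O(r)$ in $L^2$ of the unit cube, which forces $|k|\ls r$. Hence $e_n(u)\ge ck^2$. As $B=0$, Proposition \ref{prop:pos} gives $n_s\ge c$. \qed

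\section{Nonlinear estimates. Proof of Proposition \ref{prop:nonlin}}\label{sec:nonlin}

Let $1_m$ be the indicator function of $m+[0,1)^3$. For any $u\in\cC$, periodic or not, define
\begin{equation}\label{pm}
\fp_m(u)=\iint 1_m(x)|\eta(x,y)|^2dx\,dy+\frac T2\sum_\omega\int_0^1\Tr(1_m\bD R^t_\omega\bD R^0_\omega1_m)\,t\,dt .
\end{equation}
This quantity is gauge invariant, and $\cP=\sum_{m\in\Om}\fp_m$. In a \emph{complex} perturbation $w$, the functions $\bw$, $\operatorname{Re}\zeta$ and $\operatorname{Im}\zeta$ are allowed to take complex values, and $\bar h_A$ is read as $h_{-A}$.

\begin{lemma}\label{lem:local}
There are $\eps_0,\kappa>0$ with the following properties. For $u\in\cC$, the function $w\mapsto\fp_m(u+w)$ is holomorphic and $O(1)$ on the complex ball $\|w\|_\infty<4\eps_0$. If $u',w'$ is another such pair, and $u=u'$, $w=w'$ in the ball $|x-m|<r$, then
\[
|\fp_m(u+w)-\fp_m(u'+w')|\ls e^{-\kappa r}.
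\]
\end{lemma}
\begin{proof}
We use the Combes--Thomas method \cite{CT}. Let $\Pi=(p+A)\oplus(p-A)$, where $A$ is the real potential of $u$, and let $J=(\Pi^2+|\omega|)^{1/2}$. For $w=0$, the spectral theorem gives $\|JR^0_\omega J\|\ls1$. Since $\|R^t_\omega\|\le|\omega|^{-1}$ and $\|\bD\|\ls1$, two applications of the resolvent identity give the same bound for $R^t_\omega$.

The perturbation $w$ adds terms of the form $\Pi\cdot\bw$, $\bw\cdot\Pi$ and $\bw^2$, and it changes $\bD$ by $O(\|w\|_\infty)$. By the diamagnetic and Sobolev inequalities, $\|\bw J^{-1}\|\ls\|w\|_\infty$. Conjugation by $e^\phi$, with $|\nabla\phi|\le2\kappa$, adds $i\nabla\phi$ to $p$ and changes $\bD$ by $O(\kappa)$. For small $\eps_0$ and $\kappa$, a Neumann series therefore defines $R^t_\omega$ holomorphically, with
\begin{equation}\label{CT}
\|Je^\phi R^t_\omega e^{-\phi}J\|\ls1 .
\end{equation}
From now on $\phi=\kappa|x-m|$, so that \eqref{CT} holds for $\pm\phi$ and $\pm2\phi$. The operators $1_m\bD$ and $\bD e^{-\phi}$ are $O(1)$ in $S^2$. So the trace in \eqref{pm} is holomorphic and $O(\omega^{-2})$. This proves the first claim.

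For the second, we may assume $r\ge10$. Let $\chi$ be a smooth cutoff, equal to $1$ for $|x-m|\le r-4$ and to $0$ for $|x-m|\ge r-3$. Omitting $t$ and $\omega$, we have
\[
R-R'=R[\chi,\bH]R'+R(1-\chi)-(1-\chi)R'.
\]
The commutator is of first order in $\Pi$ and is supported in $|x-m|\ge r-5$. By \eqref{CT},
\[
\|e^{-\phi}(R-R')e^{-\phi}\|\ls|\omega|^{-1}e^{-\kappa r}.
\]
Also $1_m\bD=1_m\bD'$ and $\|(\bD-\bD')e^{-2\phi}\|_{S^2}\ls e^{-\kappa r}$. Now replace the factors in the trace by the primed ones, one at a time. The first difference is
\[
[1_m\bD e^{\phi}]\,[e^{-\phi}(R^t-R'^t)e^{-\phi}]\,[e^{\phi}\bD e^{-2\phi}]\,[e^{2\phi}R^01_m],
\]
with the first and third factors in $S^2$. The other two are
\[
[1_m\bD'R'^t]\,[(\bD-\bD')e^{-2\phi}]\,[e^{2\phi}R^01_m],\qquad [1_m\bD'R'^te^{2\phi}]\,[e^{-2\phi}\bD'e^{\phi}]\,[e^{-\phi}(R^0-R'^0)1_m].
\]
Each has trace norm $O(\omega^{-2}e^{-\kappa r})$. Summing over $\omega$ proves the claim.
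\end{proof}

Let $\|w\|_\infty\le2\eps_0$ and $j\le3$. If one of $w_1,\dots,w_j$ vanishes for $|x-m|<r$, then Lemma \ref{lem:local} and Cauchy's formula give
\[
|\fp_m^{(j)}(w)(w_1,\dots,w_j)|\ls e^{-\kappa r}\prod_i\|w_i\|_\infty .
\]
Decomposing each $w_i$ as $\sum_n\chi_nw_i$, we conclude that in general
\begin{equation}\label{deriv}
|\fp_m^{(j)}(w)(w_1,\dots,w_j)|\ls\prod_{i=1}^j[w_i]_m,\qquad [w]_m:=\sum_{n\in\Z^3}e^{-\kappa|n-m|/3}|w|_n .
\end{equation}

To prove \eqref{taylor}, write $\cP(w+\cA)-\cP(w)=\int_0^1\cP'(w+t\cA)\cA\,dt$. Expand $\cP'$ around $0$, where it vanishes. By \eqref{deriv}, the remainder is at most $C\sum_{m\in\Om}[\cA]_m([\cA]_m^2+[w]_m^2)$. Young's convolution inequality gives \eqref{taylor}.

Now let $w=u^\theta$ off $\Sigma$. On the ball of radius $\dist(m,\Sigma)-21$ around $m$, the function $\theta$ has a single-valued branch, which we extend to $\R^3$. By gauge invariance and Lemma \ref{lem:local}, the function
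\[
z\mapsto\fp_m(u+z\cA)-\fp_m(w+z\cA)
\]
is holomorphic and $O(e^{-\kappa\dist(m,\Sigma)})$ for $|z|<4\eps_0/\|\cA\|_\infty$. Moreover $\sum_{m\in\Om}e^{-\kappa\dist(m,\Sigma)}\ls|\Sigma|$. The value at $z=0$ gives \eqref{comp1}. Cauchy's estimate of the increment from $z=0$ to $z=1$ gives \eqref{comp2}. \qed

\section{Positivity. Proof of Proposition \ref{prop:pos}}\label{sec:pos}

By gauge invariance we may assume $\dv A=0$. Then $\|\nabla A\|_{L^2}\le\|B\|_{L^2}$. Let $\varrho(x)=(1+x^2)^{-2}$, let $k_n$ be the mean of $A$ on $n+[0,1)^3$, and put
\[
a_n=A-k_n,\qquad \beta_n=\|\varrho(\cdot-n)a_n\|_{H^1(\R^3)}.
\]
Poincar\'e's inequality along chains of unit cubes gives
\[
\sum_{n\in\Om}\|a_n\|^2_{H^1(n+j+(0,1)^3)}\ls(1+j^2)\|\nabla A\|^2_{L^2},\qquad j\in\Z^3 .
\]
Hence
\begin{equation}\label{betan}
\sum_{n\in\Om}\beta_n^2\ls\|B\|^2_{L^2}.
\end{equation}
The potentials $A$ and $a_n$ are gauge equivalent. So Lemma \ref{lem:mag} implies, for every Schwartz function $f$ on $[-\mu,\infty)$,
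\begin{equation}\label{landau}
|\Tr_\Om f(h_A)-\Tr_\Om f(h_0)|\ls\|B\|^2_{L^2}.
\end{equation}
In particular, this is the bound on $\cN$.

\medskip
\noindent\emph{Step 1: concavity.} Let $W=\Delta\Delta^*-D(h_A)^2$ and
\[
Z_\omega=(E(h_A)^2+\omega^2)^{-1/2}\,W\,(E(h_A)^2+\omega^2)^{-1/2}.
\]
We argue with $\Delta_N$, as in Lemma \ref{lem:gibbs}, and then let $N\to\infty$. The diagonal blocks of $(\bH^1)^2$ are $h_A^2+\Delta\Delta^*=E(h_A)^2+W$ and its complex conjugate. Since $\Phi$ is concave, dropping the off-diagonal blocks can only increase the trace in \eqref{Phi}. Next,
\[
\Tr_\Om\big[\Phi(E(h_A)^2+W)-\Phi(E(h_A)^2)\big]=T\sum_{\omega>0}\Tr_\Om\ln(1+Z_\omega).
\]
We use $\ln(1+z)\le z$ for $\omega>\pi T$. For $\omega=\pi T$ we use $\ln(1+z)\le z-cz^2$, which is allowed because $-1<Z_\omega\ls1$. Since $4\Phi'(E^2)=G$, we obtain
\begin{equation}\label{concave}
\cP(u)\ge\Tr_\Om f_1(h_A)+\int_\Om\mathfrak q(y)\,dy+c\Tr_\Om Z_{\pi T}^2 .
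\end{equation}
Here $f_1=\Phi(s^2)-\Phi(E^2)+D^2\Phi'(E^2)$ is a Schwartz function and, with $\eta_y=\eta(\cdot,y)$ and $v_y=v(\cdot-y)$,
\[
\mathfrak q(y)=\lan\eta_y,(1-v_yG(h_A)v_y)\eta_y\ran .
\]
For $u=0$, \eqref{concave} is an equality, with $W=0$ and $\mathfrak q=0$. So, by \eqref{landau},
\begin{equation}\label{step1}
\cP(u)-\cP(0)+C\|B\|^2_{L^2}\ge\int_\Om\mathfrak q+c\Tr_\Om Z_{\pi T}^2 .
\end{equation}

\medskip
\noindent\emph{Step 2: the shape of $\eta$.} Fix $n$ and pass to the gauge with potential $a_n$. The kernel becomes $\eta^n=e^{ik_n\cdot(x+y)}\eta$, and $\mathfrak q$ does not change. For $y\in Q_n$, decompose
\[
\eta^n_y=\psi_n(y)\,\eta_0(\cdot-y)+\eta_y^\perp,\qquad \eta_y^\perp\perp\eta_0(\cdot-y).
\]
By Lemma \ref{lem:gap}, the quadratic form $1-v_yG(h_0)v_y$ is at least $c\|\eta_y^\perp\|^2$ on $\eta_y^n$.

By Lemma \ref{lem:mag}, the operator $v_y(G(h_{a_n})-G(h_0))v_y$ has norm $O(\beta_n)$. Its expectation in the real function $\eta_0(\cdot-y)$ is even in $a_n$, because $\bar h_a=h_{-a}$. By the same lemma, this expectation is $O(\beta_n^2)$. Young's inequality now gives
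\[
\mathfrak q(y)\ge c\|\eta_y^\perp\|^2-C\beta_n^2\|\eta_y\|^2 .
\]
Let $r_n^2=\int_{Q_n}\|\eta_y^\perp\|^2dy$. Integrate over $y\in Q_n$ and sum over $n\in\Om$. Almost every point lies in the same number of cubes $Q_n$. Since $u\in\cC$, \eqref{betan} and \eqref{step1} give, for a larger $C$,
\begin{equation}\label{step2}
\sum_{n\in\Om}(r_n^2+\beta_n^2)+\Tr_\Om Z_{\pi T}^2\ls\Xi:=\cP(u)-\cP(0)+C\|B\|^2_{L^2}.
\end{equation}
The symmetry of $\eta^n$ implies
\[
\iint_{Q_n\times Q_n}|\psi_n(x)-\psi_n(y)|^2\eta_0(x-y)^2\,dx\,dy\le4r_n^2 .
\]
As $\eta_0\ge c$ near the origin, a chaining argument gives $\|\psi_n-z_n\|_{L^2(Q_n)}\ls r_n$, where $z_n$ is the mean of $\psi_n$. Thus
\begin{equation}\label{shape}
\|\eta^n-z_n\eta_0\|_{L^2(\R^3\times Q_n)}\ls r_n,\qquad |z_n|\ls1 .
\end{equation}

\medskip
\noindent\emph{Step 3: the modulus of $z_n$.} Fix a nonzero $\xi\in C_c^\infty((0,1)^3)$ and put $\xi_n=e^{-ik_n\cdot x}\xi(x-n)$. By \eqref{shape} and Lemma \ref{lem:mag} with $f=D^2$,
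\[
\lan\xi_n,W\xi_n\ran=(|z_n|^2-1)\|D(h_0)\xi\|^2+O(r_n+\beta_n).
\]
Here $D(h_0)\xi\ne0$. Let $J=(p+A)^2+1$ and $W'=J^{-1}WJ^{-1}$. If $\beta_n\le1$, then $J\xi_n$ is $O(1)$ in $L^2$ and is supported in the unit cube at $n$. So $|\lan\xi_n,W\xi_n\ran|\ls\|1_nW'1_n\|_{S^2}$. Furthermore,
\[
\sum_{n\in\Om}\|1_nW'1_n\|^2_{S^2}\le\Tr_\Om W'^2\ls\Tr_\Om Z_{\pi T}^2 .
\]
If $\beta_n>1$, then trivially $\big||z_n|-1\big|\ls\beta_n$. By \eqref{step2}, $\sum_{n\in\Om}(|z_n|-1)^2\ls\Xi$.

Finally, take $\theta=-k_n\cdot x+\frac12\arg z_n$ in the definition of $e_n(u)$. By \eqref{shape},
\[
e_n(u)\ls\beta_n^2+r_n^2+(|z_n|-1)^2 .
\]
Hence $\cE(u)\ls\Xi$. \qed

\appendix
\section{The gap equation}\label{app:gap}
The following lemma is essentially known; cf.\ \cite{BF,HS}.

\begin{lemma}\label{lem:gap}
The gap equation has a radial solution $\Delta_0\in C_c^\infty$ with $\hat\Delta_0>0$. The function $\eta_0=\frac12vG(h_0)\Delta_0$ is real, radial, continuous and positive near $0$. Moreover, $1$ is the largest eigenvalue of the compact operator $vG(h_0)v$. It is simple, with the eigenfunction $\eta_0$.
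\end{lemma}
\begin{proof}
Let $U=-(2\pi)^{-3}\hat V$. This function is analytic and nonnegative, hence positive almost everywhere. For $t=t(p)\ge0$, write $G_t=4\Phi'((p^2-\mu)^2+t^2)$. The gap equation for $t=\hat\Delta_0$ is $t=U*(tG_t)$. The map $t\mapsto tG_t$ is increasing and bounded by $1$.

By [A2] and the Birman--Schwinger principle, the operator with the kernel $G_0^{1/2}(p)U(p-q)G_0^{1/2}(q)$ has a largest eigenvalue $\lambda>1$. By the Perron--Frobenius theorem, there is a radial $t_1>0$ with $\lambda t_1=U*(t_1G_0)$, and $t_1$ is bounded. The series for $\Phi$ shows that $G_t\ge G_0/(1+t^2/\pi^2T^2)$. So a small multiple of $t_1$ is a subsolution. Its iterates increase, are bounded by $\|U\|_{L^1}$, and converge to a positive radial solution.

Since $G(p^2-\mu)\ls(1+p^2)^{-1}$, the equation $\Delta_0=v^2G(h_0)\Delta_0$ gives $\Delta_0\in L^2$, and then $\Delta_0\in C_c^\infty$ by iteration. In particular, $D$ is a Schwartz function on $[-\mu,\infty)$. Both $v$ and $G(h_0)\Delta_0$ have nonnegative Fourier transforms after squaring the first, so both are positive at $0$.

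Finally, $G^{1/2}\hat\Delta_0>0$ is an eigenfunction, with the eigenvalue $1$, of the operator with the kernel $G^{1/2}UG^{1/2}$. By the Perron--Frobenius theorem this eigenvalue is the largest one and is simple. The operator $vG(h_0)v$ has the same nonzero spectrum, with multiplicities.
\end{proof}

\section{Bounds on functions of $h_a$}

\begin{lemma}\label{lem:mag}
Let $a$ be real, with $\beta:=\|\varrho a\|_{H^1}<\infty$. Let $f=G$, or let $|f^{(k)}(s)|\le C_k\lan s\ran^{-2-k}$ on $[-\mu,\infty)$ for all $k$. Then $X_a=f(h_a)-f(h_0)$ satisfies
\begin{equation}\label{mag}
\|X_a\varrho\|_{S^2}\ls\beta,\qquad \|\varrho(X_a+X_{-a})\varrho\|\ls\beta^2 .
\end{equation}
If $f$ is a Schwartz function, then also $|\Tr1_0X_a1_0|\ls\beta^2$. The constants depend on $f$.
\end{lemma}
\begin{proof}
Let $p_a=p+a$, $R_a=(h_a-z)^{-1}$ and $\sigma=\lan z\ran/|\operatorname{Im}z|$. The spectral theorem gives $\|(p_a^2+1)R_a\|\ls\sigma$. Commuting the polynomial $\varrho^{-1}$ through $R_0$ gives $\|(p^2+1)\varrho^{-1}R_0\varrho\|\ls\sigma^5$. We have the identities
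\begin{align*}
(R_a-R_0)\varrho&=-R_a(p_a\cdot a+a\cdot p)R_0\varrho,\\
\varrho(R_a-R_0)\varrho&=-\varrho R_0(p\cdot a+a\cdot p+a^2)R_0\varrho+\varrho R_0(a\cdot p_a+p\cdot a)R_a(p_a\cdot a+a\cdot p)R_0\varrho .
\end{align*}
In the first one, use
\[
\|\varrho a(p^2+1)^{-1}\|_{S^2}+\|(p_a^2+1)^{-1}\varrho a\|_{S^2}\ls\beta,
\]
where the second term is bounded by the diamagnetic inequality. In the second one, the terms linear in $a$ cancel when we add the same expression for $-a$. The other terms are bounded using $\|\varrho a(p^2+1)^{-1/2}\|\ls\beta$, which is Sobolev's inequality. This proves \eqref{mag} for the resolvent, with a factor $\sigma^{11}$.

By the Helffer--Sj\"ostrand formula \cite{DS}, $f(h)=\pi^{-1}\int\bar\partial\tilde f(z)(h-z)^{-1}d^2z$. Under our decay assumption, $\tilde f$ can be chosen with $|\bar\partial\tilde f|\ls\lan z\ran^{-3}\sigma^{-11}$. So \eqref{mag} follows. For $f=G$, note that $G(s)-(s+\mu+1)^{-1}$ satisfies the decay assumption, and that the resolvent bounds hold at $z=-\mu-1$ with $\sigma=1$.

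For the last claim, write $f=f_1f_2$ with $f_1=(s+\mu+1)^{-2}$, and let $X^i_a=f_i(h_a)-f_i(h_0)$. The trace is even in $a$, by complex conjugation. Hence
\[
2\Tr1_0X_a1_0=\sum_\pm\Tr1_0\big[X^1_{\pm a}X^2_{\pm a}+f_1(h_0)X^2_{\pm a}+X^1_{\pm a}f_2(h_0)\big]1_0 .
\]
The first term is $O(\beta^2)$ by the first bound in \eqref{mag}. The other two are $O(\beta^2)$ by the second bound, because $\varrho^{-1}f_i(h_0)1_0$ is trace class. Indeed, it is a finite sum of operators $g_1(p)g_2(x)$ with $g_1,g_2\in\ell^1(L^2)$, and such operators are trace class \cite[Theorem 4.5]{Sim}.
\end{proof}

\end{document}
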